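\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tors}{Tors}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
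\newcommand{\bmu}{\overline\mu}
\newcommand{\tCont}{\widetilde{\Cont}_0}
\newcommand{\sh}{\mathbin\sharp}

\begin{document}

\title{A continuum of non-linear Maslov indices on lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-linear Maslov index is a quasimorphism on the universal cover of the contactomorphism group of a lens space that detects discriminant points. We construct a one-parameter family of such indices, using cohomology theories with $p$-adic coefficients. In sufficiently high dimension, for instance on $\RP^{2n-1}$ with $n\ge 12$, their homogenizations are linearly independent. Their differences descend to the identity component of the contactomorphism group, which therefore has an infinite dimensional space of homogeneous quasimorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

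A fixed point of a contactomorphism at which the contact form is preserved is called a \emph{discriminant point}. Givental \cite{Giv} discovered a homotopy invariant way of counting the times at which a contact isotopy of $\RP^{2n-1}$ acquires such points. This count, the \emph{non-linear Maslov index}, is a quasimorphism on the universal cover $\tCont$ of the identity component of the contactomorphism group. Granja, Karshon, Pabiniak and Sandon \cite{GKPS} extended it to all lens spaces $L_k^{2n-1}$. Their main theorem provides an integer valued quasimorphism of defect at most $2n+1$, which is non-negative on non-negative isotopies, is positive on positive ones, and changes only in the presence of discriminant points. At an isolated time with finitely many discriminant points it changes by at most $2$, and by at most $1$ if these points are non-degenerate or $k$ is even.

Since then, Allais \cite{All} has proved the sharp lower bound $2n$ for the number of translated points on lens spaces, and Allais, Arlove and Sandon \cite{AAS} have refined the index to a sequence of spectral selectors. Cant, Kilgore and Zhang \cite{CKZ} have constructed Floer theoretic versions of the index for more general quotients. Quasimorphisms for other prequantizations are due to Borman and Zapolsky \cite{BZ} and to Zapolsky \cite{Zap}. On a lens space the available indices use ordinary cohomology modulo a prime divisor of $k$. We know of no earlier proof that $\tCont(L_k^{2n-1})$ carries two linearly independent homogeneous quasimorphisms, or that $\Cont_0(L_k^{2n-1})$ carries a non-zero one. In this article we show that in high dimensions both groups carry a continuum of them.

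Fix $k\ge2$ and weights $w_1,\dots,w_n$ prime to $k$. Let the generator of $\Z_k$ multiply the $j$-th coordinate of $V=\C^n$ by $e^{2\pi i w_j/k}$. The lens space $L_k^{2n-1}$ is the quotient of the unit sphere, with its standard contact structure and Reeb flow $r_t[z]=[e^{it}z]$. For $\phi,\psi\in\tCont(L_k^{2n-1})$ we write $\phi\le\psi$ if $\psi\phi^{-1}$ is represented by a non-negative isotopy \cite{ElP}. The homogenization of a quasimorphism $\mu$ is $\bmu(\phi)=\lim_j\mu(\phi^j)/j$.

\begin{thm}\label{main}
Let $p$ be a prime divisor of $k$. There is a family of maps
$$\mu_a\colon\tCont(L_k^{2n-1})\to\Z,\qquad a\in[p-1,p],$$
which take the value $2nl$ on the loop $\{r_{2\pi lt}\}_{t\in[0,1]}$ for all $l\in\Z$ and satisfy the following.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item \emph{(Quasimorphism.)} $|\mu_a(\phi\psi)-\mu_a(\phi)-\mu_a(\psi)|\le n+2p+3$.
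\item \emph{(Monotonicity and positivity.)} If $\phi\le\psi$ then $\mu_a(\phi)\le\mu_a(\psi)$. In particular $\mu_a\ge0$ on non-negative isotopies. On positive isotopies $\mu_a\ge n$.
\item \emph{(Relation with discriminant points.)} Given a contact isotopy $\{\phi_t\}$ starting at the identity, put $\mu_a(t)=\mu_a([\{\phi_s\}_{s\in[0,t]}])$. If no $\phi_t$ with $t\in[t_0,t_1]$ has a discriminant point then $\mu_a(t_0)=\mu_a(t_1)$. If there is exactly one exceptional time, and at that time there are finitely many discriminant points, degenerate or not, then $|\mu_a(t_1)-\mu_a(t_0)|\le1$.
\item \emph{(Loops.)} The restriction of $\bmu_a$ to $\pi_1(\Cont_0(L_k^{2n-1}))$ does not depend on $a$.
\item \emph{(Linear independence.)} If at least $p^2(p+1)$ of the weights are congruent to one another modulo $k$, then the quasimorphisms $\bmu_a$, $a\in[p-1,p]$, are linearly independent.
\end{enumerate}
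\end{thm}

Parts (i)--(iv) are proved in Section \ref{s:maslov} and part (v) in Section \ref{s:indep}. The hypothesis of (v) holds for $\RP^{2n-1}$ when $n\ge12$, and for arbitrary weights when $n\ge(k-1)p^2(p+1)$. Under this hypothesis $n+2p+3<2n+1$, so every $\mu_a$ satisfies all the conclusions of the main theorem of \cite{GKPS}, with stronger forms of (i)--(iii). We deduce two consequences in Section \ref{s:appl}.

\begin{cor}\label{cor1}
Under the hypothesis of (v), the group $\Cont_0(L_k^{2n-1})$ admits a continuum of linearly independent homogeneous quasimorphisms. In particular its commutator length is unbounded.
\end{cor}

\begin{cor}\label{cor2}
For $n\ge12$, the group $\Ham(\CP^{n-1})$ admits a continuum of linearly independent homogeneous quasimorphisms that are Lipschitz for the Hofer metric.
\end{cor}

The closest results we know concern $\Ham(\CP^{n-1})$. Kawamoto and Shelukhin \cite{KS} proved that the Entov--Polterovich quasimorphisms \cite{EP} over $\Z_2$ and over $\C$ are different. Jo and Kang \cite{JK} found a continuum of disjoint sets that are heavy over $\Z$. Divisibility of disc counts was exploited earlier by Tonkonog and Vianna \cite{TV}.

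\begin{rmk}
The main point of the theorem is (v). The gain in (i) comes from a symmetric normalization, and for $n<2p+2$ our constant is worse than that of \cite{GKPS}. We do not know whether the $\bmu_a$ are distinct when the hypothesis of (v) fails.
\end{rmk}

The idea of the construction is the following. In \cite{GKPS} a set with a free $\Z_p$-action is measured through the vanishing of powers of an Euler class $x$ in cohomology modulo $p$. We use instead a theory in which $p$ and $x$ both have finite valuation, and $a$ is the ratio of these valuations. The resulting index is the valuation of a Fadell--Husseini ideal \cite{FH}. Indices of this kind in $K$-theory are familiar from Borsuk--Ulam theory (see \cite{Cr}) and from gauge theory \cite{Man}. To distinguish the $\bmu_a$ we evaluate them on Hamiltonians that depend on the singular values of a $(p+1)\times p^2$ matrix. The answer involves $a$ because the binomial coefficient $\binom{-p^2}{p}$ is divisible by $p$ exactly once. This computation adapts two ideas from Floer theory to generating functions: Seidel's representation for families of loops \cite{Sei,Sav}, and the Mayer--Vietoris property for commuting Hamiltonians \cite{Var}.

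The article is organized as follows. Section \ref{s:gf} collects what we need about generating functions. Section \ref{s:index} constructs the topological indices, and Section \ref{s:maslov} the maps $\mu_a$. Section \ref{s:indep} contains the computation, and Section \ref{s:appl} the applications.

\section{Generating functions}\label{s:gf}

\subsection*{Conical generating functions}
A function on a sum of copies of $V$ is \emph{conical} if it is $\Z_k$-invariant, homogeneous of degree two, and $C^1$ with Lipschitz differential. We call it \emph{regular} if the origin is its only critical point. A contact isotopy $\{\phi_t\}$ starting at the identity lifts to the flow $\{\Phi_t\}$ of a conical Hamiltonian $H_t$ on $V$, smooth away from the origin. We normalize Hamiltonians so that $\rho(z)=|z|^2$ generates $z\mapsto e^{2\pi it}z$. The isotopy is non-negative exactly when $H_t\ge0$. Non-zero fixed points of $\Phi_t$ project to discriminant points of $\phi_t$.

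A conical function $F(q,\nu)$ with $q\in V$ \emph{generates} $\Phi$ if, away from the origin, it is smooth near its fibre critical set $\{\partial_\nu F=0\}$, this set is cut out transversally, and $(q,\partial_qF)$ maps it diffeomorphically onto $\{(\frac{z+\Phi z}2,\,i(z-\Phi z))\}$. We also require the origin to be the only fibre critical point with $(q,\partial_qF)=0$. We use the following facts from \cite[Sections 2 and 4]{GKPS}, which build on \cite{Giv,Th}.

\begin{enumerate}
\renewcommand{\labelenumi}{(G\arabic{enumi})}
\item If $F$ and $F'$ generate $\Phi$ and $\Phi'$, then $\Phi'\circ\Phi$ is generated by
$$(F\sh F')(q;q_1,q_2,\nu,\nu')=F(q_1,\nu)+F'(q_2,\nu')-2\langle q_2-q,\,i(q_1-q)\rangle .$$
On the subspace $\{q=q_1\}$ this function equals $F\oplus F'$.
\item Critical points of $F$ correspond to fixed points of $\Phi$. Away from the origin the Hessian at a critical point generates $d\Phi$, and its kernel is isomorphic to $\ker(d\Phi-1)$.
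\item Every isotopy has a \emph{based} family $F_t$ of generating functions. Two based families are related by a sequence of stabilizations by non-degenerate invariant quadratic forms and of equivariant homogeneous homeomorphisms. Isotopies that are homotopic with fixed endpoints have based families with the same $F_0$, and with $F_1$ the same up to such a homeomorphism.
\item If a quadratic form $Q$ generates the identity, then $c=Q(0,\cdot)$ is non-degenerate, and subtracting from $\nu$ a linear function of $q$, smooth in $Q$, turns $Q$ into $0\oplus c$. Along a based family of quadratic forms for a loop of symplectic matrices, the positive index increases by the Maslov index of the loop. Here the loop $e^{2\pi it}$ in $U(1)$ has Maslov index $2$.
\item In a family of regular conical functions, the sets $\{F_t>0\}$ are equivariantly isotopic. If the family is non-decreasing, the inclusions between them are therefore equivariant homotopy equivalences.
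\end{enumerate}

\subsection*{Standard generating functions and monotonicity}
Cut the flow of $H_t$ into steps so short that each has a generating function $S_j$ without fibre variables. We call $F_H=S_1\sh\cdots\sh S_K$, with any choice of parentheses, a \emph{standard} generating function. It is the endpoint of a based family that starts at $0\sh\cdots\sh0$. The latter quadratic form has signature zero, because complex conjugation changes its sign. The $\sharp$-product of two standard functions is standard for the concatenated isotopy.

For a compact smooth family $H^\kappa_t$ we always use one partition for all $\kappa$. On each step $[t',t'']$,
\begin{equation}\label{variation}
\partial_\kappa S^\kappa(q)=C\int_{t'}^{t''}(\partial_\kappa H^\kappa_t)(z_t)\,dt ,
\end{equation}
where $C>0$ is a universal constant and $z_t$ is the trajectory of $H^\kappa$ with $z_{t'}+z_{t''}=2q$. Indeed, the maps of this step form a Hamiltonian path in $\kappa$, whose Hamiltonian takes the value of the above integral at $z_{t''}$. So \eqref{variation} is the Hamilton--Jacobi equation \cite[Section 2]{GKPS}. In particular
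\begin{equation}\label{mono}
H\le H'\quad\Longrightarrow\quad F_H\le F_{H'} .
\end{equation}

\section{A family of cohomological indices}\label{s:index}

Let $\Gamma=\Z_p\subset\Z_k$ and let $\chi$ be its standard character. All representations of $\Gamma$ below have no non-zero fixed vectors. In this section $a\in[p-1,p]$ is rational.

\subsection*{The cohomology theory}
Write $a=(p-1)e/(e-f)$ with integers $e>f\ge0$. Put
$$\omega=1-\varpi^e,\qquad \Lambda=\Z[\varpi]/(1+\omega+\dots+\omega^{p-1}),\qquad\beta=\varpi^f .$$
The relation is an Eisenstein polynomial in $\varpi$. So the $p$-adic completion $\cO$ of $\Lambda$ is a compact discrete valuation ring with uniformizer $\varpi$. Let $\mathbb K$ be its field of fractions, and let $x_0=(1-\omega)/\beta=\varpi^{e-f}$. We scale the valuation $v$ so that
$$v(x_0)=1,\qquad v(p)=a .$$

Let $MUP$ be periodic complex cobordism. The commutative ring spectrum $MUP\wedge\Sigma^\infty_+\mathbb N$ has even homotopy groups, and its $\pi_0$ is $\mathbb L[\varpi]$, where $\mathbb L=\Z[a_1,a_2,\dots]$ is the Lazard ring. The formal group law $x+y-\beta xy$ defines a surjection $\mathbb L[\varpi]\to\Lambda$. Its kernel is generated by a regular sequence, formed by elements $a_j-c_j(\varpi)$ and the Eisenstein polynomial. The quotient of an even commutative ring spectrum by a regular sequence is an associative ($A_\infty$) algebra over it \cite{Ang,HW}. Let $E$ be the $p$-completion of this quotient. It is $2$-periodic, with $E_0=\cO$ and $E_1=0$. It has Thom classes and Euler classes $\eu$ for complex bundles, with formal group law $x+y-\beta xy$. These classes and the scalars in $\cO$ are central.

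Write $E_\Gamma^*$ for Borel cohomology and $x=\eu(\chi)$. The Gysin sequence gives $E^1_\Gamma(\mathrm{pt})=0$ and
$$R:=E^0_\Gamma(\mathrm{pt})=\cO[[x]]/([p](x)),\qquad\text{where}\quad [w](x)=\frac{1-(1-\beta x)^w}\beta=\eu(\chi^w).$$
Since $1-\beta x_0=\omega$, substituting $x_0$ for $x$ defines a homomorphism $\ev\colon R\to\cO$. We abbreviate $v(\ev g)$ to $v(g)$. For $w$ prime to $p$ the class $[w](x)$ is a unit times $x$. Hence $v(\eu W)=\dim_\C W$ for a complex representation $W$. Finally, the polynomial $\eta=[p](x)/(x-x_0)$ is divisible by $x$ and satisfies
\begin{equation}\label{eta}
\eta g=\ev(g)\,\eta\quad\text{for all }g\in R,\qquad v(\eta)=v\big([p]'(x_0)\big)=v(p\,\omega^{p-1})=a .
\end{equation}

\subsection*{Definition and first properties}
Let $Y$ be a free $\Gamma$-space with the equivariant homotopy type of a finite dimensional complex. Let $I(Y)$ be the kernel of $R\to E^0_\Gamma(Y)$, and define
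$$\iota(Y)=\min\{v(g):g\in I(Y)\},\qquad \ind(Y)=\iota(Y)+\iota(Y*\Gamma)-1,$$
where $*$ is the join. Thus $\iota(\emptyset)=\ind(\emptyset)=0$ and $\iota(\Gamma)=1$. The term $\iota(Y*\Gamma)$ will play the role that category weight plays in \cite{All}.

\begin{prop}\label{basic}
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item An equivariant map $Y\to Y'$ gives $\iota(Y)\le\iota(Y')$ and $\ind(Y)\le\ind(Y')$.
\item If $Y=Y_1\cup Y_2$ is an invariant open cover, then $Y$ maps equivariantly to $Y_1*Y_2$. Moreover $\iota(Y_1*Y_2)\le\iota(Y_1)+\iota(Y_2)$.
\item For a complex representation $W$ we have $\iota(Y*S(W))=\iota(Y)+\dim_\C W$. For a real representation $W$ we have $\ind(Y*S(W))=\ind(Y)+\dim_{\mathbb R}W$.
\item $2\iota(Y)-1\le\ind(Y)\le2\iota(Y)$, and $\ind(Y*\Gamma)\le\ind(Y)+1$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is clear. In (ii), $Y$ is equivalent to the double mapping cylinder of the cover, which maps to the join. The ideal $I(Y)$ is the image of $E^0_\Gamma(CY,Y)\to R$, where $CY$ is the cone, and joins correspond to products of such pairs. So the cross product gives $I(Y_1)I(Y_2)\subset I(Y_1*Y_2)$, and the Thom isomorphism gives $I(Y*S(W))=I(Y)\eu(W)$. This proves (ii), and (iii) for complex $W$.

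The graph $\Gamma*\Gamma$ maps equivariantly to the circle $S(\chi)$. Therefore $\iota(Y)\le\iota(Y*\Gamma)\le\iota(Y*\Gamma*\Gamma)\le\iota(Y)+1$, which gives (iv).

For odd $p$ every $W$ has an invariant complex structure. For $p=2$ we have $S(\mathbb R)=\Gamma$ and $\Gamma*\Gamma=S(\chi)$, so $\ind(Y*S(\mathbb R))=\ind(Y)+1$. This completes (iii).
\end{proof}

The next result replaces the homology join operation of \cite{GKPS}.

\begin{prop}[Duality]\label{duality}
Let $S$ be the unit sphere of a complex representation of dimension $M$. For every invariant open $U\subset S$ there is an invariant open $U'$ with $U\cup U'=S$ and $\iota(U)+\iota(U')\le M+a$.
\end{prop}

\begin{proof}
Exhaust $U$ by compact invariant submanifolds $A_j$ of codimension zero. The groups $E^*_\Gamma(A_j)$ are compact, so $\lim^1$ vanishes and $I(U)=\bigcap I(A_j)$. As $R$ is compact, $\ev I(U)=\bigcap\ev I(A_j)$. Since $\iota\le M$, we get $\iota(U)=\iota(A)$ for some $A=A_j$. Let $A'$ be the closure of $S\smallsetminus A$. It suffices to prove $\iota(A')\le M-\iota(A)+a$, and to take for $U'$ a collar neighbourhood of $A'$.

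The stably complex manifold $L=S/\Gamma$ has $E^0(L)=R/(x^M)$ by the Gysin sequence. It is a rational homology sphere, so the torsion of this module is the ideal generated by $x$. For a finite complex $X$, the universal coefficient theorem over $\cO$ \cite[IV.4.1]{EKMM} gives a perfect pairing
$$\Tors E^0(X)\times\Tors E_{-1}(X)\to \mathbb K/\cO .$$
It is natural for maps of $E$-modules, in particular for maps of spaces and for cap product with $x$.

Choose $c\in\cO$ with $v(c)=M-\iota(A)$. We claim that $c\eta\in I(A')$, which finishes the proof by \eqref{eta}. By Poincar\'e--Lefschetz duality and periodicity, we must show that the torsion class $c\eta\cap[L]$ comes from $E_{-1}(A/\Gamma)$. For this it is enough that it pairs to zero with every torsion class $g\in E^0(L)$ that vanishes on $A/\Gamma$.

Lift such a class to $xg_1\in I(A)$, so that $v(g_1)\ge\iota(A)-1$, and write $\eta=x\eta_1$. Then
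$$\langle g,\,c\eta\cap[L]\rangle=\langle c\eta_1g,\,x\cap[L]\rangle,\qquad c\eta_1g=c\ev(g_1)\,\eta .$$
Since $v(c\ev g_1)\ge M-1$, the last class is a multiple of $x_0^{M-1}\eta=x^{M-1}\eta=x^M\eta_1$. This is zero in $E^0(L)$.
\end{proof}

\subsection*{The signature of a conical function}
For a conical function $F$ on a space $\cV$ we put
$$\iota(F)=\iota(\{F>0\}),\qquad \sgn F=\tfrac12\big(\ind\{F>0\}-\ind\{F<0\}\big).$$
For a quadratic form, $\sgn$ is half the usual signature. Proposition \ref{duality} gives $\iota(F)+\iota(-F)\le\dim_\C\cV+a$. If $F$ is regular, then slight enlargements of $\{F>0\}$ and $\{F<0\}$ of the same homotopy type cover the sphere, so $\iota(F)+\iota(-F)\ge\dim_\C\cV$. Thus for regular $F$
\begin{equation}\label{regular}
\sgn F=2\iota(F)-\dim_\C\cV+O(1),
\end{equation}
with an error bounded in terms of $p$.

\begin{lemma}\label{join}
Let $F$ be conical on $\cV$. Let $W$ be a $\Gamma$-vector bundle over a compact manifold, with a positive definite invariant quadratic form $c$. Then the inclusion
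$$\{F+c>0\}\subset(\{F>0\}\times W)\cup(\cV\times(W\smallsetminus0))$$
is an equivariant homotopy equivalence.
\end{lemma}

\begin{proof}
At time $t\in[0,1]$, fix $(z,w)$ if $F(z)>0$, and otherwise multiply $w$ by $(1+t|F(z)|/c(w))^{1/2}$. This homotopy preserves both sets, and at time one it maps the larger set into the smaller.
\end{proof}

\begin{prop}\label{sgn}
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $F\le F'$ then $\sgn F\le\sgn F'$.
\item For an invariant quadratic form $Q$ we have $\sgn(F\oplus Q)=\sgn F+\sgn Q$.
\item Restriction to an invariant complex subspace of complex codimension $j$ changes $\sgn$ by at most $j$.
\item $|\sgn(F\oplus F')-\sgn F-\sgn F'|\le2a+\frac32$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is clear. For (ii), contract the non-positive directions of $Q$. By Lemma \ref{join} we find $\{F\oplus Q>0\}\simeq\{F>0\}*S(W)$, where $W$ is the positive space of $Q$. Now apply Proposition \ref{basic}(iii), and argue in the same way for $-F$.

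For (iii), let $\cV'$ be the subspace and $U=\{\pm F>0\}$. Cover $U$ by a tubular neighbourhood of $U\cap\cV'$ and by $U\smallsetminus\cV'$. This gives a map $U\to(U\cap\cV')*S(\cV/\cV')$. Hence $0\le\ind U-\ind(U\cap\cV')\le2j$ for both signs.

For (iv), the set $\{F\oplus F'>0\}$ is covered by its parts where $F>0$ and where $F'>0$. So $\iota(F\oplus F')\le\iota(F)+\iota(F')$. Next let $U$ and $U'$ be the cones on the open sets that Proposition \ref{duality} associates with $\{F>0\}$ and $\{F'>0\}$. If the domains have complex dimensions $M$ and $M'$, the complement of the origin in their sum is covered by $\{F\oplus F'>0\}$ and the preimages of $U$ and $U'$. Therefore
$$M+M'\le\iota(F\oplus F')+\big(M+a-\iota(F)\big)+\big(M'+a-\iota(F')\big).$$
By Proposition \ref{basic}(iv), the number $\ind\{F\oplus F'>0\}-\ind\{F>0\}-\ind\{F'>0\}$ thus lies in $[-4a-1,2]$. The same holds for $-F$ and $-F'$, and (iv) follows.
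\end{proof}

\section{The non-linear Maslov indices}\label{s:maslov}

\subsection*{Definition and quasimorphism property}
For rational $a$ and a based family $F_t$ for $\{\phi_t\}_{t\in[0,1]}$, define
$$\mu_a([\{\phi_t\}])=\lceil\sgn F_1-\sgn F_0\rceil .$$
By (G3) and Proposition \ref{sgn}(ii) this is well defined on $\tCont(L_k^{2n-1})$. It equals $\lceil\sgn F_H\rceil$ for every standard generating function $F_H$. By (G4) its value on $\{r_{2\pi lt}\}$ is $2nl$.

For irrational $a$, choose rational $a_j\in[p-1,p]$ tending to $a$. Define $\mu_a(\phi)$ as the limit of $\mu_{a_j}(\phi)$ along a fixed non-principal ultrafilter. The limit is an integer, because $|\sgn F|$ is at most the complex dimension of the domain of $F$. Properties (i)--(iii) of Theorem \ref{main} pass to the limit. Since $|\mu-\bmu|$ is bounded by the defect, uniformly in $j$, we also have
\begin{equation}\label{limit}
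\bmu_a=\lim_j\bmu_{a_j}
\end{equation}
along the ultrafilter. So (iv) passes to the limit too, and in the rest of this section we take $a$ rational.

\begin{proof}[Proof of Theorem \ref{main}(i) and (ii)]
Let $F$ and $F'$ be standard. By (G1) and Proposition \ref{sgn}(iii),(iv),
$$|\sgn(F\sh F')-\sgn F-\sgn F'|\le n+2p+\tfrac32 .$$
Rounding the three terms up adds an error smaller than $2$. As the result is an integer, (i) follows.

By \eqref{mono} and Proposition \ref{sgn}(i), $\mu_a$ is a non-decreasing function of the Hamiltonian. If $\phi\le\psi$, then $\psi$ is represented by an isotopy for $\phi$ followed by a non-negative isotopy. Comparing the latter with the constant isotopy gives $\mu_a(\phi)\le\mu_a(\psi)$. The Hamiltonian of a positive isotopy is at least $\epsilon\rho$ for some small $\epsilon>0$. The time-one map of $\epsilon\rho$ is generated by $\tan(\pi\epsilon)|q|^2$, for which $\sgn=n$.
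\end{proof}

\subsection*{Relation with discriminant points}
\begin{proof}[Proof of Theorem \ref{main}(iii)]
The first statement follows from (G2) and (G5). Suppose that $t_*$ is the only exceptional time, and let $f$ be the restriction of $F_{t_*}$ to the unit sphere. For $\epsilon>0$ and $t$ near $t_*$ we have $\{f>\epsilon\}\subset\{F_t>0\}\subset\{f>-\epsilon\}$ on the sphere. By (G5) it follows that
$$\ind\{f>\epsilon\}\le\ind\{F_t>0\}\le\ind\{f>-\epsilon\}\qquad\text{for all }t\in[t_0,t_1].$$

The function $f$ has finitely many critical points at level zero. Let $T$ be an invariant union of disjoint small open balls around them, so that $T$ maps equivariantly to $\Gamma$. By the deformation lemma, for small $\epsilon$ the gradient flow maps $\{f>-\epsilon\}$ into $\{f>\epsilon\}\cup T$. This union maps to $\{f>\epsilon\}*\Gamma$. By Proposition \ref{basic}(iv), $\ind\{F_t>0\}$ therefore stays in an interval of length one. So does $\ind\{F_t<0\}$, by the same argument. Hence $\sgn F_t$ varies by at most $1$, and rounding up preserves this bound.
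\end{proof}

\subsection*{Loops}
\begin{proof}[Proof of Theorem \ref{main}(iv)]
Let $\gamma$ be a loop. After passing to its $k$-th power we may assume that its lift to $V$ is a loop. Let $F(q,\nu)$ be a standard generating function, and let $M$ be the complex dimension of its fibre. Since $F$ generates the identity, each $F(q,\cdot)$ has exactly one critical point. This point depends continuously on $q$ and is non-degenerate for $q\ne0$.

In particular $F'=F(0,\cdot)$ is regular. By continuation from a small $q\ne0$, the origin has Conley index $S^c$ for the negative gradient flow of $F'$, for some integer $c$. By homogeneity this index is the unreduced suspension of $\{F'<0\}$. So $\{F'<0\}$ has the homology of $S^{c-1}$, and likewise $\{F'>0\}$ has the homology of $S^{2M-c-1}$.

Let $Y$ be a finite free $\Gamma$-complex with the homology of $S^{c-1}$. By the Borel spectral sequence, $H^s(Y/\Gamma;\Z_p)$ is $2$-periodic for $s\ge c$, and therefore zero there. By Nakayama's lemma the same holds with coefficients in $\cO$. The class $x^j$ has Atiyah--Hirzebruch filtration at least $2j$, so it vanishes on $Y$ when $2j\ge c$. Thus $\iota(Y)\le(c+1)/2$.

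We obtain $\iota(-F')\le(c+1)/2$ and $\iota(F')\le M-(c-1)/2$. Since $\iota(F')+\iota(-F')\ge M$, this gives $\sgn F'=M-c+O(1)$. By Proposition \ref{sgn}(iii), $\mu_a(\gamma)=M-c+O(1)$, with an error bounded in terms of $n$ and $p$. The integer $M-c$ does not depend on $a$. Applying this to the powers of $\gamma$ proves (iv).
\end{proof}

\section{Linear independence}\label{s:indep}

\subsection*{A commuting family of Hamiltonians}
Put $d=p+1$ and $m=p^2$, and assume that $dm$ of the weights are congruent to $w$ modulo $k$. Arrange the corresponding coordinates of $z\in V$ in a $d\times m$ matrix $z'$. Left multiplication on $z'$ is an action of $U(d)$ on $V$ that commutes with $\Z_k$. The matrix
$$\fm(z)=z'z'^*/|z|^2$$
lies in the compact set $\cP$ of non-negative Hermitian matrices of trace at most one. Denote the eigenvalues of a Hermitian matrix by $\lambda_1\ge\dots\ge\lambda_d$, and set $\lambda_{d+1}=-\infty$ and $\Lambda_\ell=\lambda_1+\dots+\lambda_\ell$.

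A \emph{test function} is a smooth $U(d)$-invariant function $h$ on Hermitian matrices. It defines the conical Hamiltonian $\hat h=\rho\cdot(h\circ\fm)$, whose flow we denote by $\Phi^t_h$. Let $\phi_h\in\tCont(L_k^{2n-1})$ be the class of this flow up to time one. Each $\hat h$ is invariant under $U(d)\times S^1$, and is a function of the moment map $(z'z'^*,\rho)$ of this group. So these Hamiltonians Poisson commute.

Homogeneous quasimorphisms are additive on commuting elements. As in \cite{EP2,BZ}, it follows that
$$\zeta_a(h)=\bmu_a(\phi_h)/2n$$
is an additive functional with $\zeta_a(1)=1$, and it is monotone by Theorem \ref{main}(ii). It is thus given by integration against a probability measure $\nu_a$ on $\cP/U(d)$.

\begin{thm}\label{compute}
The measure $\nu_a$ is concentrated on the set $\{\lambda_1=s_a\}$, where
$$s_a=(p^2+p-a)/n .$$
\end{thm}

The measures $\nu_a$ are therefore mutually singular, which proves Theorem \ref{main}(v). We deduce Theorem \ref{compute} from two estimates.

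\begin{prop}\label{estimates}
Let $a$ be rational.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If a test function $g$ satisfies $g\ge\lambda_1$ on $\cP$, then $\zeta_a(g)\ge s_a$.
\item If $1\le \ell\le d$ and a test function $h\ge0$ has compact support in $\Omega_\ell=\{\lambda_\ell>\lambda_{\ell+1},\ \Lambda_\ell>\ell s_a\}$, then $\zeta_a(h)=0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{compute}]
Let $a$ be rational. A matrix with $\lambda_1>s_a$ lies in $\Omega_\ell$, where $\ell$ is the multiplicity of $\lambda_1$. So (ii) shows that $\lambda_1\le s_a$ on the support of $\nu_a$. Approximating $\lambda_1$ uniformly by test functions, (i) gives $\int\lambda_1\,d\nu_a\ge s_a$. Hence $\lambda_1=s_a$ almost everywhere. The case of irrational $a$ follows from \eqref{limit}.
\end{proof}

From now on $a$ is rational and we write $\zeta=\zeta_a$.

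\subsection*{Families of loops}
Fix $\ell$, a test function $g$ with $g\ge\Lambda_\ell$ on $\cP$, and an integer $N\ge1$. The symbol $O(1)$ will denote quantities bounded independently of $N$.

Let $\Gr$ be the Grassmannian of $\ell$-planes in $\C^d$. For $b\in\Gr$, let $\pi_b$ be the orthogonal projection of $V$ onto $b\otimes\C^m$, and let $H_b(z)=|\pi_bz|^2$. This Hamiltonian generates the loop $e^{2\pi it\pi_b}$. By Ky Fan's maximum principle,
$$\max_bH_b=\rho\cdot(\Lambda_\ell\circ\fm)\le\hat g .$$

Put $B=\Gr^N$. For $b=(b_1,\dots,b_N)\in B$, let $Q_b$ be the standard generating function of the concatenation of the loops of $H_{b_1},\dots,H_{b_N}$. Let $P$ be the standard generating function of $\{\Phi_g^t\}_{t\in[0,N]}$. For both we cut each unit interval into $K$ equal steps, and we first take the $\sharp$-product within each unit interval. By \eqref{mono}, $Q_b\le P$.

Each $Q_b$ is a Hermitian form that generates the identity. Let $\cW$ be its fibre, of complex dimension $2D$, and let $c_b=Q_b(0,\cdot)$ be the induced non-degenerate form on $\cW$. The positive spaces of the $c_b$ form a complex $\Gamma$-bundle $W\to B$, with a positive form $c$. After applying $\ev$, its Euler class is an element of $E^0(B)$ that is invertible in $\mathbb K\otimes E^0(B)$. For $\theta\in E_0(B)$ put
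$$\kappa(\theta)=\langle\eu(W)^{-1},\theta\rangle\in\mathbb K,\qquad\text{and let}\quad\alpha=D+N\ell ns_a .$$

\begin{lemma}\label{euler}
We have $v(\kappa(\theta))\ge-\alpha$ for all $\theta$. If $\ell=1$, equality holds for some $\theta$.
\end{lemma}

\begin{proof}
We first identify $W$. Let $N=1$. The form $Q_b$ splits along $V=\operatorname{im}\pi_b\oplus\ker\pi_b$. Its two summands are obtained by tensoring these spaces with the standard forms of the loops $e^{2\pi it}$ and $1$ in $U(1)$. By (G4), the fibre parts of those two forms have complex positive indices $K$ and $K-1$. So
$$W\cong(\operatorname{im}\pi_b)^K\oplus(\ker\pi_b)^{K-1}\cong\operatorname{im}\pi_b\oplus V^{K-1}.$$
For general $N$, (G4) identifies $Q_b$ with $(0\sh\cdots\sh0)\oplus c_{b_1}\oplus\dots\oplus c_{b_N}$ by a fibre preserving linear map. Therefore $W$ is the sum of a constant representation of dimension $D$ and of the bundles $\mathcal S_j\otimes\C^m\otimes\chi^w$, where $\mathcal S_j$ is the tautological bundle of the $j$-th factor of $B$.

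The constant summand contributes a scalar of valuation $-D$ to $\eu(W)^{-1}$. Now let $t\in E^0(\CP^p)=\cO[t]/(t^{p+1})$ be the Euler class of the tautological line. After applying $\ev$, the tensor product of this line with $\chi^w$ has Euler class $x_w+\omega^wt$, where $x_w=[w](x_0)$ has valuation $1$. We have
$$(x_w+\omega^wt)^{-m}=\sum_{j=0}^p\binom{-p^2}{j}\,\omega^{wj}x_w^{-m-j}\,t^j .$$
The binomial coefficient is $\pm p^2(p^2+1)\cdots(p^2+j-1)/j!$. It is divisible by $p$ exactly twice for $0<j<p$, and exactly once for $j=p$. The valuations of the coefficients of $t^j$ are thus
$$-m\quad(j=0),\qquad -m+2a-j\quad(0<j<p),\qquad -m+a-p\quad(j=p).$$
Since $p-1\le a\le p$, the smallest is the last one, and it equals $-ns_a$. For $\ell=1$ this proves both claims, by the K\"unneth formula.

For general $\ell$, pull back to the full flag manifold of $\C^d$. This is split injective on $E^0$, and it splits the tautological bundle into $\ell$ lines, each pulled back from $\CP^p$. So each of the $N$ factors of $\eu(W)^{-1}$ has coefficients of valuation at least $-\ell ns_a$.
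\end{proof}

For a conical function $F$ on $\cV$ put $\cH^*(F)=E_\Gamma^*(\cV,\{F>0\})$. Restriction to the origin is a map $\res\colon\cH^0(F)\to R$ with image $I(\{F>0\})$.

Now let $F$ be any standard generating function, and set
$$X=P\sh F,\qquad Z=0\sh F .$$
Let $\cV_0$ be the domain of $Z$. By (G4) there are equivariant linear isomorphisms $L_b$ from $\cV_0\oplus\cW$ to the domain of $X$, smooth in $b$ and not depending on $F$ except through its domain, with $(Q_b\sh F)\circ L_b=Z\oplus c_b$. They restrict to a map $\Theta$ on $\cV_0\times W$, and
\begin{equation}\label{compare}
X\circ\Theta=Z+c+\delta,\qquad\text{where}\quad\delta=(P-Q_b)\circ\Theta\ge0 .
\end{equation}
For $\theta\in E_0(B)$ define an $R$-linear map $u_\theta$ as the composition
$$\cH^*(X)\xrightarrow{\ \Theta^*\ }E^*_\Gamma(\cV_0\times W,\{Z+c>0\})\cong\cH^*(Z)\otimes_\cO E^0(B)\xrightarrow{\ 1\otimes\theta\ }\cH^*(Z).$$
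The isomorphism comes from Lemma \ref{join}, the Thom isomorphism, and the K\"unneth formula, as $B$ has only even cells. Restrict $\Theta^*y$ to $\{0\}\times B$, where the Thom class becomes $\eu(W)$. This gives
\begin{equation}\label{transfer}
\ev\res(u_\theta y)=\kappa(\theta)\,\ev\res(y)\qquad\text{for }y\in\cH^0(X).
\end{equation}

Choose $\epsilon\in(0,\frac12)$ such that $e^{2\pi i\epsilon}\Phi_g^N$ has no non-zero fixed point. This is possible because the excluded values are, up to sign and integers, the action spectrum of the induced Hamiltonian diffeomorphism of $\CP^{n-1}$, which has measure zero.

\begin{proof}[Proof of Proposition \ref{estimates}(i)]
Take $\ell=1$ and let $F$ be standard for $\epsilon\rho$. Then $X$ and $Z$ are regular. By \eqref{transfer} and Lemma \ref{euler}, $\iota(X)\ge\iota(Z)+\alpha$. The complex dimensions of the domains of $X$ and $Z$ differ by $2D$, so \eqref{regular} gives
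$$\sgn X\ge\sgn Z+2Nns_a+O(1).$$
But $\sgn X=2nN\zeta(g)+O(1)$ and $\sgn Z=n$. Let $N\to\infty$.
\end{proof}

\subsection*{Localization}
Let $h$ be as in Proposition \ref{estimates}(ii). The function $\Lambda_\ell$ is smooth on $\Omega_\ell$. Interpolating between $\Lambda_\ell$ and a large constant, we choose $g$ so that
$$g\ge\Lambda_\ell\ \text{ and }\ g>\ell s_a\ \text{ on }\cP,\qquad g=\Lambda_\ell\ \text{ on an invariant open set }\Omega\text{ with }\operatorname{supp}h\subset\Omega\subset\Omega_\ell .$$
In particular $\zeta(g)>\ell s_a$.

On the open cone $U=\fm^{-1}(\Omega)$, let $\fb(z)\in\Gr$ be the sum of the eigenspaces of $\fm(z)$ for $\lambda_1,\dots,\lambda_\ell$. The map $\fb$ is $U(d)$-equivariant, hence a submersion. For $z\in U$, the function $b\mapsto\hat g(z)-H_b(z)$ is non-negative and vanishes only at $\fb(z)$. This minimum is non-degenerate because $\lambda_\ell>\lambda_{\ell+1}$. Thus $d\hat g=dH_{\fb(z)}$ at $z$, and
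\begin{equation}\label{flow}
\Phi^t_g(z)=e^{2\pi it\pi_{\fb(z)}}z\qquad\text{for }z\in U .
\end{equation}
So $\Phi_g^1$ is the identity on $U$.

\begin{lemma}\label{maslov}
For $z\in U$ and $b=\fb(z)$, the Maslov index of the loop $d\Phi^t_g(z)$, $t\in[0,1]$, exceeds that of $e^{2\pi it\pi_b}$ by $\dim_{\mathbb R}\Gr$.
\end{lemma}

\begin{proof}
The Hamiltonian $\hat g-H_b$ generates the circle action $e^{-2\pi it\pi_b}\Phi_g^t$ on $U$. This action fixes $\fb^{-1}(b)$ pointwise. It covers, via $\fb$, an action on $\Gr$ whose weights at $b$ are $\pm1$. Its linearization at $z$ therefore has exactly $\dim_\C\Gr$ non-zero weights, all equal to $\pm1$. They are all $+1$, since $\hat g-H_b$ has a minimum at $z$.
\end{proof}

For $\sigma\in[0,1]$ put
$$\Psi_\sigma=e^{2\pi i\epsilon}\,\Phi_h^{\sigma N}\circ\Psi ,$$
where $\Psi$ is the time-one map of a small conical Hamiltonian whose support, with the origin removed, lies in $U$. Outside $U$ the maps $\Psi_\sigma$ and $\Psi_\sigma\Phi_g^N$ have no non-zero fixed points, by the choice of $\epsilon$. On $U$ the two maps coincide. For small $\Psi$, the map $\Psi_0$ has no non-zero fixed point.

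We choose $\Psi$ so that $(\sigma,z)\mapsto\Psi_\sigma(z)-z$ is transverse to zero on $[0,1]\times S(V)$ and on $\{1\}\times S(V)$. To do so, note that for small $\Psi$ all zeros lie near the support of $\hat h$. Finitely many conical Hamiltonians supported in $U$ have differentials that span the cotangent spaces of $V$ there. Parametric transversality now applies to their small linear combinations. It follows that non-zero fixed points occur only for finitely many $\sigma$, all in $(0,1)$. They form finitely many rays, along which the kernel of $d\Psi_\sigma-1$ is the radial line.

Let $F^\sigma$ be the standard generating function formed by one step for $\Psi$, followed by the flow of $\epsilon\rho+\sigma N\hat h$. Put $X^\sigma=P\sh F^\sigma$ and $Z^\sigma=0\sh F^\sigma$. Both families are non-decreasing in $\sigma$. At a non-zero fixed point $z$ we have $\hat h(\Psi z)>0$: otherwise $d\hat h$ would vanish at $\Psi z$, and $z$ would be fixed by $\Psi_0$. By \eqref{variation}, the derivatives $\partial_\sigma X^\sigma$ and $\partial_\sigma Z^\sigma$ are thus positive on the critical rays.

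Let $u=u_{[B]}$, where $[B]$ is the fundamental class. The same pullback, Thom isomorphism and integration over $B$ define, for $\sigma\le\sigma'$, maps
\begin{equation}\label{relative}
u\colon E_\Gamma^*(\{X^{\sigma'}>0\},\{X^\sigma>0\})\longrightarrow E^*_\Gamma(\{Z^{\sigma'}>0\},\{Z^\sigma>0\}).
\end{equation}
By naturality, all the maps $u$ are compatible with the exact sequences of triples.

\begin{prop}\label{iso}
The map \eqref{relative} is an isomorphism for $\sigma=0$ and $\sigma'=1$.
\end{prop}

\begin{proof}
On an interval without non-zero fixed points both groups vanish, by (G5). By the five lemma it suffices to treat a short interval $[\sigma,\sigma']$ around a value $\sigma_0$ at which such fixed points exist. Write $X$, $Z$, $F$ for the functions at $\sigma_0$.

By a \emph{positive disc} at a critical point we mean a small disc centred there, whose tangent space is a maximal positive subspace for the Hessian. The critical points on the unit sphere are non-degenerate and are crossed transversally. By Morse theory, each of the two groups in \eqref{relative} therefore restricts isomorphically onto $\bigoplus E^*(\Delta,\partial\Delta)$. Here the sum has one positive disc $\Delta$ for each $\Gamma$-orbit of fixed rays of $\Psi_{\sigma_0}$. We show that $u$ is diagonal with respect to these decompositions, with invertible entries.

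Fix a non-zero fixed point $z\in U$. Let $\xi\in\cV_0$ be the corresponding critical point of $Z$, let $\Delta$ be a positive disc at $\xi$, and put $b_*=(\fb(z),\dots,\fb(z))\in B$. We write $(\xi,b)$ for the point of $\cV_0\times W$ given by $\xi$ and the zero vector over $b$.

\emph{Step 1: the function $b\mapsto\delta(\xi,b)$ vanishes only at $b_*$, where it has a non-degenerate minimum.}
The point $\Theta(\xi,b)$ is the critical point of $Q_b\sh F$ that corresponds to $z$. In each step of $Q_b$, its coordinate is the midpoint of the corresponding piece of the orbit $e^{2\pi it\pi_{b_j}}z$. Apply \eqref{variation} to $H_{b_j}+\tau(\hat g-H_{b_j})$, $\tau\in[0,1]$, and sum over the steps. We get
$$\delta(\xi,b)=\int_0^1\delta_\tau(b)\,d\tau,\qquad\delta_\tau\ge0,\qquad\delta_0(b)=C\sum_{j=1}^N\big(\hat g(z)-H_{b_j}(z)\big),$$
with $\delta_\tau(b)$ smooth in $(\tau,b)$. The formula for $\delta_0$ holds because $\hat g-H_{b_j}$ is constant along that orbit. For $b=b_*$ the orbit is a trajectory for every $\tau$, by \eqref{flow}, so $\delta_\tau(b_*)=0$. The claim holds for $\delta_0$, and therefore for the integral.

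\emph{Step 2: a small ball $\Delta'$ around $(\xi,b_*)$ in $\Delta\times W$ is mapped by $\Theta$ to a positive disc for $X$.}
The non-negative function $P-Q_{b_*}$ vanishes at $\Theta(\xi,b_*)$. So this point is critical for $X$, and it corresponds to $z$. On $\Delta\times W$, both $Z+c$ and $\delta$ in \eqref{compare} are non-negative and vanish at $(\xi,b_*)$. The Hessian of $Z+c$ there has kernel $T_{b_*}B$, and the Hessian of $\delta$ is positive on this kernel by Step 1. Hence $X\circ\Theta$ has positive definite Hessian on $\Delta'$ at its centre.

It remains to check that $\dim\Delta'$ is the positive index of the Hessian of $X$. The Hessian of $P$ at this point is a standard generating form for the loop $d\Phi_g^t(z)$, $t\in[0,N]$. By (G4) it is equivalent to $0\oplus c'$ for a non-degenerate form $c'$ on $\cW$. So the Hessian of $X$ is equivalent to the sum of $c'$ and the Hessian of $Z$. By (G4) and Lemma \ref{maslov}, the positive index of $c'$ exceeds that of $c_{b_*}$ by $N\dim_{\mathbb R}\Gr=\dim_{\mathbb R}B$. The positive index of the Hessian of $X$ is thus
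$$\dim\Delta+\operatorname{rank}_{\mathbb R}W+\dim_{\mathbb R}B=\dim\Delta' .$$

\emph{Step 3: conclusion.}
Let $W_1$ be the unit disc bundle of $W$. On the compact manifold $\Delta\times W_1$, the function $X\circ\Theta$ is positive except at $(\xi,b_*)$, by \eqref{compare} and Step 1. So for $\sigma$ close to $\sigma_0$, the complement of the interior of $\Delta'$ is mapped into $\{X^\sigma>0\}$.

For a class $y$ in the source of \eqref{relative}, the restriction of $u(y)$ to $(\Delta,\partial\Delta)$ is the integral of $\Theta^*y$ over the factor $W_1$. The class $\Theta^*y$ is the extension by zero of its restriction to $(\Delta',\partial\Delta')$. Extension by zero followed by integration takes the Thom class of the centre of $\Delta'$ to that of the centre of $\Delta$, up to sign. So it is an isomorphism $E^*(\Delta',\partial\Delta')\to E^*(\Delta,\partial\Delta)$. By Step 2, this proves the claim about $u$.
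\end{proof}

\begin{proof}[Proof of Proposition \ref{estimates}(ii)]
We first show that
\begin{equation}\label{MV}
\iota(X^1)\le a+\max\{\iota(X^0),\ \iota(Z^1)+\alpha\}.
\end{equation}
By Proposition \ref{iso} and the exact sequences, a class $y\in\cH^0(X^0)$ extends to $\cH^0(X^1)$ as soon as $u(y)$ extends to $\cH^0(Z^1)$.

Shrinking $\Psi$ to the identity deforms $Z^0$ through regular functions to a non-degenerate Hermitian form. So $\cH^0(Z^0)$ is a free $R$-module on a Thom class $\mathfrak t$, and $v(\res\mathfrak t)$ is finite. Choose $y_0\in\cH^0(X^0)$ with $v(\res y_0)=\iota(X^0)$, and write $u(y_0)=f_0\mathfrak t$. Choose a class in $\cH^0(Z^1)$ that realizes $\iota(Z^1)$, and let $f_1\mathfrak t$ be its image in $\cH^0(Z^0)$. By \eqref{transfer} and Lemma \ref{euler},
$$v(f_0)-v(f_1)\ge\iota(X^0)-\alpha-\iota(Z^1).$$
Take $\gamma\in\cO$ of valuation $\max\{0,\iota(Z^1)+\alpha-\iota(X^0)\}$, so that $v(\gamma f_0)\ge v(f_1)$. By \eqref{eta}, the class $u(\gamma\eta y_0)=\gamma\ev(f_0)\eta\mathfrak t$ is an $\cO$-multiple of $\ev(f_1)\eta\mathfrak t=\eta f_1\mathfrak t$. It therefore extends to $\cH^0(Z^1)$. Hence $\gamma\eta y_0$ extends to $\cH^0(X^1)$, which gives \eqref{MV}.

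The functions $X^0$, $X^1$ and $Z^1$ are regular, so \eqref{regular} turns \eqref{MV} into
$$\sgn X^1\le\max\{\sgn X^0,\ \sgn Z^1+2N\ell ns_a\}+O(1).$$
The isotopies of $\Psi$ and of $\epsilon\rho$ have $|\mu_a|\le n$. By the quasimorphism property, the three signatures are therefore $2nN(\zeta(g)+\zeta(h))$, $2nN\zeta(g)$ and $2nN\zeta(h)$, up to $O(1)$. Letting $N\to\infty$ we obtain
$$\zeta(g)+\zeta(h)\le\max\{\zeta(g),\ \zeta(h)+\ell s_a\}.$$
Since $\zeta(g)>\ell s_a$ and $\zeta(h)\ge0$, this forces $\zeta(h)=0$.
\end{proof}

\section{Applications}\label{s:appl}

\subsection*{Quasimorphisms on the contactomorphism group}
We prove Corollary \ref{cor1}. For $a\in[p-1,p)$ put $q_a=\bmu_a-\bmu_p$. By Theorem \ref{main}(iv), $q_a$ vanishes on the central subgroup $\pi_1(\Cont_0)$ of $\tCont$. A homogeneous quasimorphism is additive on commuting elements, so $q_a$ descends to $\Cont_0(L_k^{2n-1})$. The $q_a$ are linearly independent by Theorem \ref{main}(v). The group $\Cont_0$ is perfect \cite{Ryb}, and a quasimorphism is bounded on products of a bounded number of commutators. Since $q_a$ is unbounded, so is the commutator length.

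\subsection*{Quasimorphisms on the Hamiltonian group}
We prove Corollary \ref{cor2} by restricting to strict contactomorphisms, as Ben Simon \cite{BS} did for Givental's index. Take $k=p=2$ and $n\ge12$. A Hamiltonian $H_t$ on $\CP^{n-1}$ lifts to the conical Hamiltonian $\rho H_t$. The resulting contactomorphisms of $\RP^{2n-1}$ form a central extension of $\Ham(\CP^{n-1})$ by the circle of Reeb rotations. Each $q_a$ vanishes on this circle, because all the $\zeta_a$ agree on constants. So $q_a$ descends to $\Ham(\CP^{n-1})$. The elements $\phi_h$ are lifts of Hamiltonian flows, so the $q_a$ remain linearly independent by Theorem \ref{compute}.

Finally, let $\phi$ and $\phi'$ be the lifts for $H_t$ and $H_t'$. Both commute with the Reeb flow. Applying \eqref{mono} to their iterates gives
$$2n\int_0^1\min(H_t-H'_t)\,dt\le\bmu_a(\phi)-\bmu_a(\phi')\le2n\int_0^1\max(H_t-H_t')\,dt$$
for every $a$. Hence $|q_a(\phi)-q_a(\phi')|$ is at most $2n$ times the integral of the oscillation of $H_t-H'_t$. This is the Lipschitz property for the Hofer metric.

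\end{document}
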